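\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\EQ}{\mathbf E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\flow}{\operatorname{sf}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Spectral flow and transport]{Spectral flow, absolutely continuous spectrum and the absence of diffusion in two dimensions}
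\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two theorems are proved about what the Phillips--Raeburn spectral flow, and its absence, mean for a covariant random operator on $\Z^d$. First, the flow is carried by the absolutely continuous spectrum of the individual samples. Nonzero flow therefore forces absolutely continuous spectrum at any strength of disorder. We also deduce that the Anderson model is never ballistic. Second, we treat time reversal invariant systems, where the flow vanishes. For the Anderson model with Cauchy disorder of any strength, the mean square displacement is $O(t)$ in every dimension. In dimension two the displacement is $o(\sqrt t)$ in probability, and there is no absolutely continuous spectrum.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An action of $\R$ on a $C^*$-algebra, with generator $\partial$ and invariant trace $\tau$, assigns to a smooth unitary $u$ the real number $\frac1{2\pi i}\tau(u^*\partial u)$. Lesch \cite{L} and Phillips and Raeburn \cite{PR} identified this number, up to sign, with a Toeplitz index. Carey, Gayral, Phillips, Rennie and Sukochev \cite{CGPRS} derived it from the nonunital local index formula of \cite{CGRS}. They also showed that it is a spectral flow, along a path whose members need not be Fredholm.

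A principal use of such indices, going back to \cite{BES}, is to decide whether a disordered medium conducts. There $u=(u_\omega)$ is a random operator on $\ell^2(\Z^d)$, $\tau$ is the trace per unit volume, and $\partial$ is a commutator with a position operator. The difficulty is that $\tau$ sees the density of states, which does not determine the spectral type of $u_\omega$. We ask what the spectral flow says about the operators $u_\omega$ themselves, and how much transport survives when a symmetry makes the flow vanish. There are two main results.

The first (Proposition \ref{key} and Theorem \ref{ac}) is that the singular spectrum of $u_\omega$ carries no flow. If the flow is nonzero, then almost every $u_\omega$ has absolutely continuous spectrum on the whole circle. For example, the side surface of a three dimensional quantum Hall insulator has absolutely continuous spectrum throughout the bulk gap, however strong the surface disorder. The same estimate shows that ballistic motion of an ergodic operator takes place only in the absolutely continuous subspace. Combining this with rank one scattering, we find that the Anderson model has mean square displacement $o(t^2)$, in every dimension and for every nondegenerate single site law (Theorem \ref{ballistic}).

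The second result (Theorems \ref{unitary} and \ref{lloyd}) concerns time reversal invariant systems. Let $H=H_0+V$ on $\ell^2(\Z^d)$. Here $H_0$ is the lattice Laplacian, or any bounded real covariant self-adjoint operator of finite range, and the $V(x)$ are independent Cauchy variables of arbitrarily small width. This is Lloyd's version \cite{Ll} of the Anderson model. We prove that in every dimension
$$
\E\sum_x|x|^2\,|\ip{\delta_x}{e^{-itH}\delta_0}|^2\leq C|t|\qquad\mbox{for all }t,
$$
and that the Kubo conductivity is bounded. For $d=2$ we prove further that for every $\delta>0$
$$
\E\sum_{|x|>\delta\sqrt t}|\ip{\delta_x}{e^{-itH}\delta_0}|^2\longrightarrow0\qquad(t\to\infty),
$$
and that $H$ almost surely has no absolutely continuous spectrum. This is the absence of diffusion in two dimensions predicted by Abrahams, Anderson, Licciardello and Ramakrishnan \cite{AALR}. The proof rests on an exact formula, Proposition \ref{mono}, which says that the derivative of a diffusion constant with respect to the time scale is minus a square.

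For the ordinary trace, the link between trace class commutators and absolutely continuous spectrum is classical; see \cite{Pu}. Its index form is due to Asch, Bourget and Joye \cite{ABJ}, and Bols and Werner \cite{BW} applied it to one dimensional edges. These arguments do not cover $d\geq2$, where the commutator is trace class only per unit area. In that setting nonzero indices were known to exclude quantitative forms of localisation \cite{PSB,SBS}. Simon \cite{S1} excluded ballistic motion for point spectrum.

Localisation in two dimensions and quantum diffusion are Problems 2 and 3 of \cite{S2}, where they are posed for the uniform distribution. Localisation holds at large disorder and at extreme energies \cite{FS,AM}. At weak disorder, diffusion has been established on long finite time scales \cite{ESY,BDH}. I know of no earlier diffusive upper bound valid for all times at weak disorder in $d\geq2$. This and the other comparisons are to the best of my knowledge, and very recent preprints may have escaped me.

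Several tools are borrowed. The passage between Cauchy potentials and uniform phases is from \cite{FGP}. Averaging over a rank one perturbation is as in \cite{SW}, and we use the mass transport principle as in \cite{AL}. Equation \eqref{loop} resembles the evolution equations for resolvents of random matrices in \cite{vSW,YY}.

The results have limits. We do not prove pure point spectrum in two dimensions, and the $o(\sqrt t)$ statement holds in probability, not in mean square. The Cauchy law is essential to the proof of the second result. The question in \cite{CGPRS} about endpoints that are not unitarily equivalent is not addressed.

Section \ref{sec:prelim} fixes notation. Section \ref{sec:flow} proves the first result and its consequences. Section \ref{sec:main} proves the second, first for unitaries and then for Hamiltonians.

\section{Technical preliminaries}\label{sec:prelim}

\subsection{Background material}

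Let $\Z^d$ act on a standard probability space $(\Omega,\PP)$ by measure preserving maps $T_z$, and let $\h$ be a separable Hilbert space with orthonormal basis $(e_\lambda)$. A \emph{covariant operator} is a measurable, essentially bounded family $a=(a_\omega)$ of operators on $\ell^2(\Z^d,\h)$ whose matrix entries satisfy
$$
a_\omega(x+z,y+z)=a_{T_z\omega}(x,y).
$$
These operators form a von Neumann algebra $\M$, with faithful normal semifinite trace $\tau(a)=\E\Tr a(0,0)$. We write $\|a\|_2=\tau(a^*a)^{1/2}$. Let $X=(X_1,\dots,X_d)$ be the position operators, and put
$$
\alpha_q(a)=e^{iq\cdot X}ae^{-iq\cdot X},\qquad \nabla_qa=\alpha_q(a)-a,\qquad q\in\R^d.
$$
Inner products are linear in the second variable.

\begin{definition}
An operator $a\in\M$ has \emph{short range} if
$$
\sum_{x\neq0}|x|\operatorname*{ess\,sup}_\omega\Tr|a_\omega(x,0)|<\infty.
$$
The \emph{spectral flow} of a short range unitary $u$ in direction $j$ is
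$$
\flow_j(u)=\tau(u^*[X_j,u]).
$$
\end{definition}

The name comes from \cite{CGPRS}. The action $t\mapsto\operatorname{Ad}e^{2\pi itX_j}$ gives a Phillips--Raeburn spectral triple with operator $\D$, and this triple is nonunital if $\dim\h=\infty$. When $u-1$ lies in its smooth algebra, $\flow_j(u)$ equals $-\operatorname{Index}(PuP)$, where $P=\chi_{[0,\infty)}(\D)$. This is the spectral flow from $\D$ to $u^*\D u$ in the sense of that paper. Our proofs use only the trace formula.

Let $\N\supset\M$ consist of the operators that are covariant under the subgroup $\{z_1=0\}$. It is an algebra of the same kind, with $\Z^{d-1}$ in place of $\Z^d$ and $\ell^2(\Z,\h)$ in place of $\h$. Denote its trace by $\tau_\perp$. The projection $\Pi=\chi_{[0,\infty)}(X_1)$ belongs to $\N$.

\begin{lemma}\label{half}
If $a\in\M$ has short range, then $[\Pi,a]\in\LL^1(\N,\tau_\perp)$, and $\tau_\perp(b[\Pi,a])=\tau(b[X_1,a])$ for every $b\in\M$.
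\end{lemma}

\begin{proof}
Write $a$ as the sum of its diagonals $\{a(y+x,y)\}_y$, $x\in\Z^d$. The factor $\Pi(y+x)-\Pi(y)$ equals $\operatorname{sign}x_1$ for exactly $|x_1|$ values of $y_1$, and vanishes otherwise. So the diagonal with index $x$ contributes at most $|x_1|\,\E\Tr|a(x,0)|$ to the trace norm. It contributes $x_1\E\Tr b(0,x)a(x,0)$ to both traces.
\end{proof}

\subsection{Spreading of wave packets}

Here $\h=\C$, and $U(t)$ is a measurable group of covariant unitaries, with $t\in\Z$ or $t\in\R$. Set
$$
\pi_t(x)=\E|U(t)(x,0)|^2,\qquad N_q(t)^2=\|\nabla_qU(t)\|_2^2=\sum_x|e^{iq\cdot x}-1|^2\pi_t(x).
$$
The group property gives $N_q(-t)=N_q(t)$ and $N_q(t)\leq N_q(s)+N_q(t-s)$. Hence
\begin{equation}\label{subadd}
N_q(t)^2\leq4\operatorname*{mean}_{0\leq s\leq t}N_q(s)^2.
\end{equation}
We call the group \emph{subdiffusive} if $\sum_{|x|>\delta\sqrt t}\pi_t(x)\to0$ as $t\to\infty$, for every $\delta>0$. By the continuity theorem for characteristic functions, this is equivalent to $N_{\xi/\sqrt t}(t)\to0$ for every $\xi\in\R^d$.

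The next lemma is the argument of Guarneri \cite{Gu} and Last \cite{La}.

\begin{lemma}\label{guarneri}
If $d\leq2$, a subdiffusive group almost surely has no absolutely continuous spectrum.
\end{lemma}

\begin{proof}
Fix $\Lambda>0$. Let $\psi$ be the spectral component of $\delta_0$ on which its spectral measure is absolutely continuous with density at most $\Lambda$. By Plancherel's theorem, the integral (or sum) over $t$ of $|\ip{\delta_x}{U(t)\psi}|^2$ is at most $2\pi\Lambda$, for each $x$. Let $\chi$ be the projection onto $\{|x|\leq\delta\sqrt T\}$. Then
$$
\|\psi\|^2=\ip{U(t)\delta_0}{U(t)\psi}\leq\|\chi U(t)\psi\|+\|(1-\chi)U(t)\delta_0\|.
$$
Average over $0\leq t\leq T$ and over $\omega$. This gives
$$
\E\|\psi\|^2\leq(2\pi\Lambda\operatorname{rank}\chi/T)^{1/2}+o(1).
$$
Since $d\leq2$, letting $T\to\infty$ and then $\delta\to0$ shows that $\psi=0$ almost surely. As $\Lambda$ is arbitrary, $\delta_0$ lies in the singular subspace. By covariance, so does every $\delta_x$.
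\end{proof}

\section{Spectral flow and absolutely continuous spectrum}\label{sec:flow}

\subsection{A trace estimate}

For a finite measure $\nu$ on $\T$, let $\nu'$ be the density of its absolutely continuous part with respect to $d\theta/2\pi$, and let $\mathcal P\nu$ be its Poisson integral. The following holds in any algebra of covariant operators. We shall apply it in $\N$.

\begin{prop}\label{key}
Let $u,\phi\in\M$, with $u$ unitary and $0\leq\phi\leq1$. Suppose that $J=u^*\phi u-\phi$ is trace class. Let $\nu_{\lambda,\omega}$ be the spectral measure of $u_\omega$ for the vector $|J_\omega|^{1/2}(\delta_0\otimes e_\lambda)$. Then the measure $m(I)=\tau(J\chi_I(u))$ is absolutely continuous, and
$$
|m'(\theta)|\leq2\,\E\sum_\lambda\min\big(1,\nu'_{\lambda,\omega}(\theta)\big)\qquad\mbox{for almost every }\theta.
$$
\end{prop}

\begin{proof}
For $|z|<1$ put
$$
u_z=(u-z)(1-\bar zu)^{-1},\qquad R_z=(1-|z|^2)^{1/2}(1-\bar zu)^{-1}.
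$$
Multiplying out gives
$$
J_z:=R_z^*JR_z=u_z^*\phi u_z-\phi.
$$
Since $u_z$ is unitary, $\|J_z\|\leq1$. Also $\tau(J_z)=\mathcal Pm(z)$, because $R_zR_z^*$ is the Poisson kernel evaluated at $u$.

Let $Y=|J|^{1/2}R_z$, so that $J_z=Y^*\operatorname{sign}(J)Y$. By \cite[Lemma 2.5]{FK}, the generalised singular values satisfy $\mu_t(J_z)\leq\mu_{t/2}(Y)^2=\mu_{t/2}(YY^*)$. Therefore
$$
|\mathcal Pm(z)|\leq\int_0^\infty\min\big(1,\mu_{t/2}(YY^*)\big)\,dt=2\tau\big(\min(1,YY^*)\big).
$$
The diagonal entry of $(YY^*)_\omega$ at $\delta_0\otimes e_\lambda$ is $\mathcal P\nu_{\lambda,\omega}(z)$. The function $\min(1,t)$ is concave. Jensen's inequality, applied for each $\omega$ and $\lambda$, therefore gives
$$
|\mathcal Pm(z)|\leq2\,\E\sum_\lambda\min\big(1,\mathcal P\nu_{\lambda,\omega}(z)\big).
$$

Put $z=re^{i\theta}$ and let $r\to1$. By Fatou's theorem on radial limits, each summand converges in $L^1(\T)$ to $\min(1,\nu'_{\lambda,\omega})$. Its $L^1$ norm is at most $\nu_{\lambda,\omega}(\T)$, and $\E\sum_\lambda\nu_{\lambda,\omega}(\T)=\tau(|J|)<\infty$. So the whole right side converges in $L^1(\T)$. The measures $\mathcal Pm(re^{i\theta})\,d\theta/2\pi$ converge weakly to $m$, and the result follows.
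\end{proof}

\subsection{The Phillips--Raeburn examples}

Let $\Sigma_{ac}(u_\omega)$ be the set of $\theta$ at which the spectral measure of some basis vector $\delta_x\otimes e_\lambda$ has positive density. This is the essential support of the absolutely continuous spectrum. For any vector, the density of its spectral measure vanishes almost everywhere off this set.

\begin{theorem}\label{ac}
Suppose that the action on $\Omega$ is ergodic, and let $u\in\M$ be a short range unitary. If $\flow_j(u)\neq0$ for some $j$, then $\Sigma_{ac}(u_\omega)$ has full Lebesgue measure in $\T$ for almost every $\omega$.
\end{theorem}

\begin{proof}
We may take $j=1$. Apply Proposition \ref{key} in $\N$ with $\phi=\Pi$, so that $J=u^*[\Pi,u]$. For $n\geq1$,
$$
n\,\tau_\perp(Ju^n)=\tau_\perp([\Pi,u^n])=0,
$$
since the trace class operator $[\Pi,u^n]$ is off-diagonal with respect to $\Pi$. The measure $m$ is real, so it has constant density $\tau_\perp(J)$. By Lemma \ref{half} this constant is $\flow_1(u)\neq0$.

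The proposition now shows that, for almost every $\theta$, the event $\{\omega:\theta\in\Sigma_{ac}(u_\omega)\}$ has positive probability. This event is invariant, so it has probability one. Fubini's theorem finishes the proof.
\end{proof}

For an example, take a bounded ergodic Hamiltonian of finite range on $\ell^2(\Z^{d+1},\C^N)$ with a spectral gap $\Delta$. Let $\widehat H$ be its restriction to $\Z^d\times\mathbb N$, plus any bounded covariant self-adjoint term of finite range supported near the boundary. Assume that the translations parallel to the boundary act ergodically. Let $f$ be a smooth nondecreasing function going from $0$ to $1$, with $f'$ supported in $\Delta$, and put $u=\exp(2\pi if(\widehat H))$.

The bulk-boundary correspondence \cite[Chapters 4, 5 and 7]{PSB} provides two facts. First, the matrix entries of $u-1$ decay faster than any power, both in the distance between the sites and in their distance from the boundary. So $u$ has short range, with $\h=\ell^2(\mathbb N,\C^N)$. Second, $\flow_j(u)$ is, up to sign, the Chern number of the bulk Fermi projection in the plane spanned by the $j$th direction and the normal.

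\begin{corollary}
If one of these Chern numbers is nonzero, then almost surely the absolutely continuous spectrum of $\widehat H_\omega$ contains $\Delta$.
\end{corollary}

\begin{proof}
Given an open interval $I$ with closure in $\Delta$, choose $f$ with $f'>0$ exactly on $I$. Then $e^{2\pi if}$ maps $I$ diffeomorphically onto $\T\setminus\{1\}$, and equals $1$ off $I$. Apply Theorem \ref{ac}.
\end{proof}

\subsection{Ballistic motion}

From now on $\h=\C$. Let $H=H_0+V$, where $H_0\in\M$ is self-adjoint of short range and $V$ is a covariant real potential, not necessarily bounded. The velocity $v=i[H_0,X_1]$ is bounded, and on the domain of $X_1$
\begin{equation}\label{heis}
e^{itH}X_1e^{-itH}=X_1+tA_t,\qquad A_t=\frac1t\int_0^te^{isH}ve^{-isH}ds.
\end{equation}
By the mean ergodic theorem in $\LL^2(\M,\tau)$, the averages $A_t$ have a common limit $\bar v\in\M$ as $t\to\pm\infty$. This \emph{asymptotic velocity} is self-adjoint and commutes with $H$. Moreover $\tau(b\bar v)=\tau(bv)$ whenever $b\in\M$ commutes with $H$.

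\begin{theorem}\label{ballistic}
(i) Almost surely, $\bar v_\omega$ vanishes on the singular subspace of $H_\omega$.

(ii) Suppose that $H_0$ has real entries, and that the $V(x)$ are independent of $H_0$, mutually independent, identically distributed and not constant. Then $\bar v=0$, and
$$
\E\sum_x|x|^2|\ip{\delta_x}{e^{-itH}\delta_0}|^2=o(t^2).
$$
\end{theorem}

\begin{proof}
(i) The projection $P_s$ onto the singular subspace is covariant and commutes with $\bar v$. Let $Q=P_s\chi_{(0,\infty)}(\bar v)$ and $u=(H-i)(H+i)^{-1}$. Then
$$
u^*[\Pi,u]=2i(H-i)^{-1}[\Pi,H_0](H+i)^{-1},
$$
which is trace class in $\N$. Apply Proposition \ref{key} in $\N$ with $\phi=Q\Pi Q$. Now $J=Qu^*[\Pi,u]Q$, and $|J|^{1/2}$ has range in the singular subspace. So $m=0$. By Lemma \ref{half},
$$
0=\tau_\perp(J)=-2\tau\big(Q(1+H^2)^{-1}v\big)=-2\tau\big(Q(1+H^2)^{-1}\bar v\big).
$$
The operator in the last trace is positive with support $Q$, so $Q=0$. The same argument applies to $-\bar v$.

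(ii) Choose $t_n\to\infty$ with $\sum_n\|A_{\pm t_n}-\bar v\|_2^2<\infty$. Then $A_{\pm t_n}\to\bar v$ strongly for all $\omega$ in a set $\Omega_0$ of full measure. By Fubini's theorem, for almost every $\omega\in\Omega_0$ there is $\omega'\in\Omega_0$ such that
$$
H':=H_{\omega'}=H_\omega+\lambda|\delta_0\rangle\langle\delta_0|,\qquad\lambda\neq0.
$$
Fix such a pair and drop $\omega$ from the notation.

Put $W_t=e^{itH'}e^{-itH}$. For $\psi,\psi'$ in the domain of $X_1$, equation \eqref{heis} gives
$$
\ip{(X_1/t+A'_t)\psi'}{W_t\psi}=\ip{\psi'}{W_t(X_1/t+A_t)\psi}.
$$
Thus $\bar v'W_t-W_t\bar v\to0$ weakly along $t=\pm t_n$. The wave operators $W_\pm=\lim_{t\to\pm\infty}W_tP_{ac}(H)$ exist by the Kato--Rosenblum theorem, and so they satisfy $\bar v'W_\pm=W_\pm\bar v$. Hence the scattering operator $\mathcal S=W_+^*W_-$ commutes with $\bar v$.

Let $\mathcal K$ be the absolutely continuous part of the cyclic subspace generated by $H$ and $\delta_0$, and let $F(z)=\ip{\delta_0}{(H-z)^{-1}\delta_0}$. We use the scattering theory of a rank one perturbation \cite[Section 6.7]{Y}. The operator $\mathcal S-P_{ac}(H)$ vanishes on $\mathcal K^\perp$. On $\mathcal K$, the operator $\mathcal S$ is multiplication by
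$$
\frac{1+\lambda F(E-i0)}{1+\lambda F(E+i0)},
$$
which differs from $1$ wherever $\operatorname{Im}F(E+i0)>0$. So $\mathcal K$ is the closure of the range of $\mathcal S-P_{ac}(H)$, and $\bar v$ preserves $\mathcal K$.

As $H$ has simple spectrum on $\mathcal K$, the restriction of $\bar v$ to $\mathcal K$ is a real function of $H$. It therefore commutes with complex conjugation, which preserves $\mathcal K$. But conjugation takes $A_t$ to $-A_{-t}$, and hence $\bar v$ to $-\bar v$. So $\bar v=0$ on $\mathcal K$. Together with (i), this gives $\bar v\delta_0=0$ almost surely, that is, $\bar v=0$.

Finally, $\E\|X_1e^{-itH}\delta_0\|^2=t^2\|A_t\|_2^2=o(t^2)$, and the other coordinates are treated in the same way.
\end{proof}

\section{From time reversal to the absence of diffusion}\label{sec:main}

\subsection{The statement of the main results}

Let $S\in\M$ be a unitary such that the commutators $[X_j,S]$ are bounded. Let $Z$ be the diagonal unitary with entries $s_x$, $x\in\Z^d$, where the $s_x$ are uniform on $\T$, mutually independent and independent of $S$. Put
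$$
U=SZ,\qquad \sigma_0=\sum_x|x|^2\,\E|S(x,0)|^2<\infty.
$$
If $S$ has short range, then $\flow_j(U)=\sum_xx_j\E|S(x,0)|^2$. When this is nonzero and the system is ergodic, Theorem \ref{ac} gives absolutely continuous spectrum.

For the rest of the paper we assume time reversal invariance, in the form
$$
S(x,y)=S(y,x).
$$
This makes the spectral flow vanish.

\begin{theorem}\label{unitary}
There is an absolute constant $C$ such that, for every $d$ and every $n\geq0$,
$$
\E\sum_x|x|^2|U^n(x,0)|^2\leq C\sigma_0n.
$$
If $d\leq2$, the group $(U^n)$ is subdiffusive, and $U$ almost surely has no absolutely continuous spectrum.
\end{theorem}

\begin{theorem}\label{lloyd}
Let $H_0\in\M$ be real, self-adjoint and of finite range, and let $\gamma>0$. Let the $V(x)$ be mutually independent and independent of $H_0$, with density $\gamma/\pi(\lambda^2+\gamma^2)$. Put $H=H_0+V$.

(i) For every $d$ there are $C,\eta_0>0$ such that, for all $t,E\in\R$ and $0<\eta\leq\eta_0$,
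\begin{align*}
\E\sum_x|x|^2|e^{-itH}(x,0)|^2&\leq C|t|,\\
\eta^2\,\E\sum_x|x|^2|(H-E+i\eta)^{-1}(x,0)|^2&\leq\frac C{1+E^2}.
\end{align*}

(ii) If $d\leq2$, the group $(e^{-itH})$ is subdiffusive, and $H$ almost surely has no absolutely continuous spectrum.
\end{theorem}

Up to normalisation, the second quantity in (i) is the Kubo conductivity at Fermi energy $E$ and relaxation rate $\eta$. The proofs occupy the remainder of the section.

\subsection{Notation and the dependence on one phase}

For $0<r<1$ put $\rho=r^2$, $\eps=1-r^2$ and
$$
K=(Z^*-rS)^{-1}=Z(1-rU)^{-1}.
$$
The matrix $K$ is symmetric. It has bounded commutators with the $X_j$, so its columns $k_y=K\delta_y$ lie in their domains. Define
$$
n_y=\eps\|k_y\|^2,\qquad p_y(x)=\frac{|k_y(x)|^2}{\|k_y\|^2},\qquad c_y=\sum_x(x-y)\,p_y(x).
$$
Thus $p_y$ is a random probability distribution, and $c_y\in\R^d$ is its mean displacement. The symmetry of $K$ gives
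\begin{equation}\label{balance}
n_yp_y(x)=\eps|K(x,y)|^2=n_xp_x(y).
\end{equation}
We also use the bounded self-adjoint operator $w=S^*[X_1,S]$, which does not depend on $Z$.

\begin{lemma}\label{one}
Fix $y$ and write $s=s_y$. There are an operator $K^y$, a vector $a$ and a number $f$, none depending on $s$, such that
$$
K(x,x')=K^y(x,x')+g\,a(x)a(x'),\qquad k_y=ga,\qquad g=\frac s{1-sf},
$$
and $\kappa:=1-|f|^2=\eps\|a\|^2>0$. Moreover:

(i) $p_y(x)=\eps|a(x)|^2/\kappa$ does not depend on $s$, and $n_y=\kappa|g|^2$.

(ii) $n_y\,ds$ is a probability measure on $\T$, where $ds$ is normalised Haar measure. Under it, $g=(\bar f+\zeta)/\kappa$ with $\zeta$ uniform on $\T$.

(iii) $r^2\ip{k_y}{wk_y}=\eps\,(c_y)_1\|k_y\|^2$.
\end{lemma}

\begin{proof}
Let $K^y$ be the inverse of the compression of $Z^*-rS$ to $\delta_y^\perp$, extended by zero. Put $a=\delta_y+rK^yS\delta_y$ and $f=r(Sa)(y)$. Then $a(y)=1$ and
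$$
(Z^*-rS)a=(\bar s-f)\delta_y.
$$
The formulas for $k_y$ and $K$ are now the Schur complement formula for a symmetric matrix.

The last display also shows that $|r(Sa)(x)|=|a(x)|$ for $x\neq y$. Summing the squares gives $r^2\|a\|^2=\|a\|^2-1+|f|^2$. This is the formula for $\kappa$, and (i) follows. Summing with the weight $x_1-y_1$ instead gives
$$
r^2\ip{Sa}{(X_1-y_1)Sa}=\ip a{(X_1-y_1)a}.
$$
Since $w=S^*(X_1-y_1)S-(X_1-y_1)$, this proves (iii).

For (ii), let $\zeta=(s-\bar f)/(1-sf)$. Then $\bar f+\zeta=\kappa g$. The map $s\mapsto\zeta$ is a M\"obius transformation of $\T$, and its Jacobian is $\kappa/|1-sf|^2=n_y$.
\end{proof}

Averaging over $s_0$ gives $\E n_0=1$ and $\E p_0(x)=\eps\E|K(x,0)|^2$. The law of $Z$ is invariant under multiplication by a common phase, so different powers of $U$ are orthogonal on average. With $\pi_n(x)=\E|U^n(x,0)|^2$, we obtain
\begin{equation}\label{abel}
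\E p_0(x)=\eps\sum_{n\geq0}\rho^n\pi_n(x).
\end{equation}
Consequently
\begin{equation}\label{abelq}
\eps\|\nabla_qK\|_2^2=\sum_x|e^{iq\cdot x}-1|^2\,\E p_0(x)=\eps\sum_{n\geq0}\rho^nN_q(n)^2.
\end{equation}

\subsection{A monotonicity formula}

Put
$$
M(\rho)=\sum_x|x|^2\,\E p_0(x),\qquad\beta(\rho)=\E|c_0|^2.
$$
These are finite, because the Leibniz rule gives $\sum_x|x|^2\pi_n(x)\leq n^2\sigma_0$.

\begin{prop}\label{mono}
For $0<\rho<1$,
$$
\frac d{d\rho}\Big(\frac{\eps M}\rho\Big)=-\frac{2\beta}{\rho^2},\qquad\mbox{and}\qquad\lim_{\rho\to0}\frac{\eps M}\rho=\sigma_0.
$$
In particular $M\leq\rho\sigma_0/\eps$ and $\int_0^1\beta\,d\rho\leq\sigma_0/2$.
\end{prop}

\begin{proof}
We have $\partial_r(rK)=K+rKSK=KZ^*K$. Hence
$$
\partial_r|rK(x,0)|^2=2r\operatorname{Re}\sum_yK(x,y)\,\bar s_y\,K(y,0)\,\overline{K(x,0)},
$$
and the sum converges absolutely, with a bound uniform in $\omega$. In the notation of Lemma \ref{one}, the term with index $y$ is
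$$
a(x)a(0)\,\frac s{(1-sf)^2}\Big(\overline{K^y(x,0)}+\frac{\bar s}{1-\bar s\bar f}\,\overline{a(x)a(0)}\Big).
$$
Integrate over $s$. The first part contains only positive powers of $s$, and so contributes nothing. The second part contributes
$$
|a(x)a(0)|^2\sum_{n\geq0}(n+1)|f|^{2n}=\frac{|a(x)a(0)|^2}{\kappa^2}=\frac{p_y(x)p_y(0)}{\eps^2}.
$$
Taking expectations and using covariance, we get
\begin{equation}\label{loop}
\frac d{d\rho}\Big(\frac\rho\eps\,\E p_0(x)\Big)=\frac1{\eps^2}\,\E\sum_yp_0(x+y)\,p_0(y).
\end{equation}
The sum on the right is the law of the difference of two independent samples from the same distribution $p_0$. This is where the symmetry of $S$ is used: without it, the two factors would come from a column and a row of $K$.

Multiply \eqref{loop} by $|x|^2$ and sum over $x$. By \eqref{abel} the left side is a power series with nonnegative coefficients, so the sum and the derivative commute. We find
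$$
\frac d{d\rho}\Big(\frac{\rho M}\eps\Big)=\frac{2M-2\beta}{\eps^2},\qquad\mbox{that is,}\qquad\rho\eps M'=M-2\beta.
$$
This rearranges to the stated formula. The limit at $\rho=0$ is read off from \eqref{abel}.
\end{proof}

For $0<\eps_0\leq1/4$, choose $\eps\in[\eps_0,2\eps_0]$ at which $\beta$ is least, and call it the \emph{good value} for $\eps_0$. Then
\begin{equation}\label{good}
\eps\beta\leq2\int_{1-2\eps_0}^{1-\eps_0}\beta\,d\rho\longrightarrow0\qquad(\eps_0\to0).
\end{equation}

\subsection{Two dimensions}

The natural length at parameter $\eps$ is $\ell=\eps^{-1/2}$. By \eqref{good}, the centre of $p_0$ is small compared with $\ell$ at good values. In two dimensions this forces the whole distribution to be narrow.

\begin{prop}\label{planar}
Let $d\leq2$, and let $\eps\to0$ along a sequence with $\eps\beta\to0$. Then $\sum_{|y|>\delta\ell}\E p_0(y)\to0$ for every $\delta>0$. In particular $\eps\|\nabla_qK\|_2^2\to0$ whenever $q=O(\sqrt\eps)$.
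\end{prop}

The idea is that a region of size $\ell$ contains only boundedly many states in a spectral window of width $\eps$. Changing a single phase then mixes two columns of $K$ by an amount of order one. This lets us control off-diagonal matrix elements of $w$ by diagonal ones.

We work on the space of triples $(\omega,x,y)$ with the probability measure
$$
\Q=n_0\,p_0(x)\,p_0(y)\,\PP(d\omega),
$$
and write $\EQ$ for its expectation. Under $\Q$, both $x$ and $y$ have law $\E p_0$. A sequence of random variables is called $O(1)$ if it is tight under $\Q$, and $o(1)$ if it tends to zero in probability. We must prove $|y|/\ell=o(1)$.

By \eqref{balance} and translation invariance, every nonnegative covariant function $F_\omega(\cdot,\cdot)$ satisfies
\begin{equation}\label{rev}
\EQ F(0,y)=\EQ F(y,0).
\end{equation}
We also need two elementary estimates. If $\zeta$ is uniform on $\T$, $z\in\C$, $t\in\R$ and $0<\delta<1$, then
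\begin{equation}\label{anti}
\operatorname{Prob}\big(|z+\zeta|\leq\delta\big)\leq\delta,\qquad\operatorname{Prob}\big(|t+2\operatorname{Re}(z\zeta)|<\delta|z|\big)\leq C\sqrt\delta.
\end{equation}

For sites $x,y$ and $\Lambda\geq1$, define
$$
b(x,y)=\frac{|K(x,y)|}{\sqrt{n_xn_y}},\qquad W(x,y)=\ell\,\frac{|\ip{k_x}{wk_y}|}{\|k_x\|\,\|k_y\|},\qquad L_\Lambda(x)=\sum_{|z-x|\leq\Lambda\ell}\eps n_z.
$$
Note that $p_x(y)=\eps n_yb(x,y)^2$.

\begin{lemma}\label{tight}
We have $\EQ|y|^2\leq\sigma_0\ell^2$ and $\EQ L_\Lambda(0)\leq C_\Lambda:=(2\Lambda+1)^2+8$. Moreover $1/b(0,y)=O(1)$ and $W(0,0)+W(y,y)=o(1)$.
\end{lemma}

\begin{proof}
The first bound is Proposition \ref{mono}.

For the second, put $R=(1-rU)^{-1}$. Then $\eps^2K^*K=\eps(R+R^*-1)$, and this operator lies between $0$ and $4$. Changing $s_0$ changes it by an operator of rank at most two and norm at most $4$. Now $L_\Lambda(0)$ is the trace of its compression to a ball, so $L_\Lambda(0)$ exceeds its average over $s_0$ by at most $8$. Since $n_0$ has average $1$ over $s_0$,
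$$
\EQ L_\Lambda(0)=\E\big(n_0L_\Lambda(0)\big)\leq8+\E L_\Lambda(0)\leq8+\eps(2\Lambda\ell+1)^d\leq C_\Lambda.
$$
This is the only step of the proof of Proposition \ref{planar} that uses $d\leq2$.

Since $p_0(y)=\eps n_yb(0,y)^2$, we get
$$
\Q\big(b(0,y)\leq\delta\big)\leq\Q(|y|>\Lambda\ell)+\delta^2\,\EQ L_\Lambda(0)\leq\sigma_0\Lambda^{-2}+\delta^2C_\Lambda.
$$
Thus $1/b(0,y)=O(1)$.

Finally, Lemma \ref{one}(iii) gives $W(0,0)\leq\sqrt\eps\,|c_0|/r^2$. As $c_0$ does not depend on $s_0$, we have $\EQ W(0,0)^2\leq\eps\beta/r^4\to0$. By \eqref{rev}, the same holds for $W(y,y)$.
\end{proof}

\begin{lemma}\label{pair}
We have $b(0,y)=O(1)$ and $W(0,y)=o(1)$.
\end{lemma}

\begin{proof}
By \eqref{balance}, the law of $(\omega,y)$ under $\Q$ is $n_yp_y(0)\,\PP(d\omega)$. Condition on $y$, on $S$ and on all phases except $s_y$. By Lemma \ref{one} at the site $y$,
$$
k_0=k+\zeta h,\qquad h=a(0)\,a/\kappa,
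$$
where $\zeta$ is uniform, and $k$ and $h$ do not depend on $\zeta$. The vector $h$ is parallel to $k_y$. Also
$$
\frac{\|h\|^2}{\|k_0\|^2}=\frac{|a(0)|^2}{\kappa n_0}=b(0,y)^2.
$$
Dividing by $\|h\|$, write $\psi=k_0/\|h\|=\psi_0+\zeta e$, where $\|e\|=1$. Then
$$
1/b(0,y)=\|\psi\|\geq|\ip e{\psi_0}+\zeta|,
$$
and the first estimate in \eqref{anti} gives $b(0,y)=O(1)$.

By Lemma \ref{tight}, $\ell|\ip\psi{w\psi}|=W(0,0)/b(0,y)^2=o(1)$. On the other hand,
$$
\ell\ip\psi{w\psi}=t+2\operatorname{Re}(z\zeta),\qquad z=\ell\ip{\psi_0}{we},
$$
where $t$ is real, and neither $t$ nor $z$ depends on $\zeta$. The second estimate in \eqref{anti} gives, for $\delta>0$ and $0<\delta'<1$,
$$
\Q(|z|>\delta)\leq\Q\big(\ell|\ip\psi{w\psi}|\geq\delta\delta'\big)+C\sqrt{\delta'}.
$$
So $z=o(1)$. Therefore
$$
W(0,y)=b(0,y)\,\ell|\ip\psi{we}|\leq b(0,y)\big(|z|+W(y,y)\big)=o(1).\qedhere
$$
\end{proof}

\begin{lemma}\label{triple}
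We have $W(x,y)=o(1)$.
\end{lemma}

\begin{proof}
Condition on $x$, $y$, $S$ and all phases except $s_0$, and use Lemma \ref{one} at the site $0$. It gives
$$
K(x,y)=(z+\zeta)\,a(x)a(y)/\kappa,
$$
with $\zeta$ uniform and $z$ not depending on $\zeta$. Since $|a(x)a(y)|/\kappa=|K(x,0)K(0,y)|/n_0$, this says that
$$
b(x,y)=|z+\zeta|\,b(0,x)\,b(0,y).
$$
By \eqref{anti} and Lemma \ref{tight}, $1/b(x,y)=O(1)$.

Let $\mathcal G$ be the event on which
$$
b(0,x),\ \ b(0,y),\ \ 1/b(x,y),\ \ |x|/\ell\ \leq\ \Lambda\qquad\mbox{and}\qquad L_\Lambda(x)\leq\Lambda'.
$$
By \eqref{rev}, $L_\Lambda(x)$ has the same law as $L_\Lambda(0)$. Choosing first $\Lambda$ and then $\Lambda'$ large, we can therefore make $\Q(\mathcal G)$ as close to $1$ as we like, uniformly along the sequence. On $\mathcal G$,
$$
n_0p_0(x)p_0(y)=\eps^2n_0n_xn_y\,b(0,x)^2b(0,y)^2\leq\Lambda^6\,\eps n_0\cdot n_xp_x(y).
$$
Sum this over $x$ and $y$ on the event $\mathcal G\cap\{W(x,y)>\delta\}$, take expectations, and translate each term by $-x$. The factors $\eps n_{-x}$ with $|x|\leq\Lambda\ell$ then add up to $L_\Lambda(0)$, which is at most $\Lambda'$ on the translated event. We obtain
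$$
\Q\big(\mathcal G\cap\{W(x,y)>\delta\}\big)\leq\Lambda^6\Lambda'\,\Q\big(W(0,y)>\delta\big).
$$
The right side tends to zero by Lemma \ref{pair}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}]
We first record two identities:
$$
rKS=(\eps K-Z)K^*,\qquad\eps K-Z=rZ(1-rU)^{-1}(U-r).
$$
To check the first, multiply by $K^{-1}$ on the left and by $(K^*)^{-1}$ on the right; both sides become $rU-r^2$. The second follows from $K=Z(1-rU)^{-1}$, and shows that $\eps K-Z$ is $r$ times a unitary.

Put $\Theta=K^*wK$. Then
\begin{equation}\label{theta}
[X_1,K]=rKSwK=(\eps K-Z)\Theta.
\end{equation}
By Proposition \ref{mono},
$$
\|\Theta\|_2^2=\|[X_1,K]\|_2^2/r^2\leq M/(r^2\eps)\leq\sigma_0/\eps^2.
$$
Now $|\Theta(z,y)|=\ell\sqrt{n_zn_y}\,W(z,y)$. So by \eqref{rev} the quantity
$$
\Gamma(y)=\sum_z\eps n_zW(z,y)^2
$$
satisfies $\EQ\Gamma(y)=\EQ\Gamma(0)=\eps^2\|\Theta\|_2^2\leq\sigma_0$.

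Take the $(0,y)$ entry of \eqref{theta} and divide by $\ell\sqrt{n_0n_y}$. This gives
\begin{equation}\label{last}
\frac{|y_1|}\ell\,b(0,y)\leq W(0,y)+\sum_z\sqrt{p_0(z)}\,\sqrt{\eps n_z}\;W(z,y).
\end{equation}
Let $\mathcal B$ be the set of $z$ with $|z|>\Lambda\ell$ or $W(z,y)>\delta$. By the Cauchy--Schwarz inequality, applied separately off $\mathcal B$ and on $\mathcal B$, the sum in \eqref{last} is at most
$$
\delta\sqrt{L_\Lambda(0)}+\sqrt{p_0(\mathcal B)\,\Gamma(y)}.
$$
By Lemmas \ref{tight} and \ref{triple}, $\limsup\EQ p_0(\mathcal B)=\limsup\Q(x\in\mathcal B)\leq\sigma_0\Lambda^{-2}$. The expectation of the sum therefore has upper limit at most $\delta\sqrt{C_\Lambda}+\sigma_0/\Lambda$. Let $\delta\to0$ and then $\Lambda\to\infty$ to see that the sum is $o(1)$.

Since $W(0,y)=o(1)$ and $1/b(0,y)=O(1)$, inequality \eqref{last} gives $y_1/\ell=o(1)$. The same argument applies to the other coordinate. The last assertion of the proposition follows from \eqref{abelq}.
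\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
For $n\geq4$, let $\eps$ be the good value for $1/n$. Then $\rho^n\geq1/16$. So \eqref{subadd}, \eqref{abelq} and Proposition \ref{mono} give
$$
N_q(n)^2\leq C\eps\|\nabla_qK\|_2^2\leq C|q|^2M\leq C|q|^2\sigma_0n.
$$
Divide by $|q|^2$ and let $q\to0$ along each coordinate axis. Fatou's lemma gives the bound on the second moment. For $n<4$ it follows from $\sum_x|x|^2\pi_n(x)\leq n^2\sigma_0$.

If $d\leq2$, take $q=\xi/\sqrt n$. Then $N_q(n)\to0$, by \eqref{good} and Proposition \ref{planar}. Thus the group is subdiffusive, and Lemma \ref{guarneri} applies.
\end{proof}

\subsection{From unitaries to Hamiltonians}

It remains to prove Theorem \ref{lloyd}. After rescaling, we may assume $\gamma=1$. Fix $E\in\R$, and put $m=1+|E|$, $A=H_0-E$ and
$$
S=(1+iA)(1-iA)^{-1},\qquad Z=(1+iV)(1-iV)^{-1}.
$$
The unitary $S$ is symmetric because $A$ is real, and the entries of $Z$ are uniform on $\T$ because $V$ is Cauchy.

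Constants below depend only on $H_0$. The singular values of $1-iA$ lie between two constant multiples of $m$. From $1+S=2(1-iA)^{-1}$ and $\|\nabla_qA\|\leq C|q|$ we get
$$
\|\nabla_qS\|\leq C|q|m^{-2},\qquad\sigma_0\leq Cm^{-4}.
$$
In particular, the preceding subsections apply to $S$ and $Z$.

\begin{lemma}\label{compare}
Let $G=(H-E+i\eta)^{-1}$. There is $\eta_0>0$ such that, for $0<\eta\leq\eta_0$ and $\eta m^{-2}\leq\eps\leq2\eta m^{-2}$,
$$
\eta\|\nabla_qG\|_2^2\leq Cm^{-2}\big(\eps\|\nabla_qK\|_2^2+|q|^2\big).
$$
\end{lemma}

\begin{proof}
Put $B=1+rS$. If $\eta_0$ is small, the singular values of $B$ lie between two constant multiples of $1/m$. Define $A_r=i(2B^{-1}-1)$. Direct calculation gives
$$
\operatorname{Im}A_r=\eps|B|^{-2},\qquad A_r-A=i(1-r)B^{-1}(1+iA).
$$
Using $\|\nabla_qB^{-1}\|\leq C|q|$, we deduce that
\begin{equation}\label{Ar}
\operatorname{Im}A_r\geq\eta/C,\qquad\|A_r-A\|\leq C\eta,\qquad\|\nabla_q(A_r-A)\|\leq C\eta|q|.
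\end{equation}
So $G_r=(V+A_r)^{-1}$ exists, and $\|G_r\|\leq C/\eta$.

Put $Y=1+Z^*=2(1+iV)^{-1}$. Then $K^{-1}=Y-B$, and
$$
V+A_r=-2i(Y^{-1}-B^{-1})=2iY^{-1}K^{-1}B^{-1}.
$$
Hence
$$
2iG_r=BKY=B+BKB.
$$
Since $\|K\|_2^2=1/\eps$, it follows that
\begin{equation}\label{Gr}
\eta\|G_r\|_2^2\leq Cm^{-2},\qquad\eta\|\nabla_qG_r\|_2^2\leq Cm^{-2}\big(\eps\|\nabla_qK\|_2^2+|q|^2\big).
\end{equation}

By the resolvent identity and \eqref{Ar}, $G=G_rT=T'G_r$ with $\|T\|,\|T'\|\leq C$. As $\alpha_q$ fixes $V$, we have $\nabla_qG=-\alpha_q(G)(\nabla_qA)G$. Therefore
\begin{align*}
\|\nabla_qG\|_2&\leq C\|\alpha_q(G_r)(\nabla_qA)G_r\|_2\\
&\leq C\|\nabla_qG_r\|_2+C\|\alpha_q(G_r)\,\nabla_q(A_r-A)\,G_r\|_2.
\end{align*}
By \eqref{Ar}, the last term is at most $C|q|\,\|G_r\|_2$. Now apply \eqref{Gr}.
\end{proof}

Proposition \ref{mono} gives $\eps\|\nabla_qK\|_2^2\leq|q|^2\sigma_0/\eps\leq C|q|^2/\eta$. With Lemma \ref{compare}, this yields
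\begin{equation}\label{kubo}
\eta^2\|\nabla_qG\|_2^2\leq C|q|^2m^{-2}.
\end{equation}
Dividing by $|q|^2$ and letting $q\to0$ proves the second estimate in Theorem \ref{lloyd}(i).

Now let $N_q$ refer to the group $e^{itH}$. We have $G=-i\int_0^\infty e^{is(H-E+i\eta)}ds$. Taking $\eta=1/t$ with $t\geq1/\eta_0$, inequality \eqref{subadd} and Plancherel's theorem give
\begin{equation}\label{time}
N_q(t)^2\leq4e^2\eta\int_0^\infty e^{-2\eta s}N_q(s)^2ds=\frac{2e^2}\pi\int_\R\eta\|\nabla_qG\|_2^2\,dE.
\end{equation}
By \eqref{kubo}, the right side is at most $C|q|^2t$. For $0\leq t<1/\eta_0$ the same bound follows from $N_q(t)\leq t\|\nabla_qH_0\|$. Letting $q\to0$ as before proves the first estimate in (i).

Finally, let $d\leq2$ and $q=\xi/\sqrt t$. For each fixed $E$, apply Lemma \ref{compare} with the good value $\eps$ for $\eta m^{-2}$. Then $q=O(\sqrt\eps)$. By \eqref{good} and Proposition \ref{planar}, the integrand on the right of \eqref{time} tends to zero as $t\to\infty$. By \eqref{kubo}, it is dominated by $C|\xi|^2m^{-2}$, which is integrable in $E$. Hence $N_{\xi/\sqrt t}(t)\to0$. The group is subdiffusive, and Lemma \ref{guarneri} excludes absolutely continuous spectrum. Theorem \ref{lloyd} is proved. \qed

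\end{document}
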